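\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Diffmu}{\mathrm{Diff}_{\mu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[A Lagrangian obstruction to shortest paths]{A Lagrangian obstruction to shortest paths for the two-dimensional Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the shortest path problem for a two-dimensional ideal fluid can have no solution. For every $k$ we construct a planar domain with real-analytic boundary and an area-preserving $C^k$ diffeomorphism, isotopic to the identity, which is not the endpoint of any length-minimizing path. On a disc with a smooth metric, the diffeomorphism can be taken to be an isometry. The infimum of the length is realized by a steady flow with infinite vorticity at a fixed point, whose flow map becomes regular again after half a turn. We prove minimality one trajectory at a time, using an index form estimate and the Calabi invariant.
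\end{abstract}

\maketitle

\section{Introduction}

It has long been unknown whether two configurations of a two-dimensional ideal fluid can always be joined by a shortest path; see \cite{AK, DE, KMS} for the history. In three dimensions Shnirelman~\cite{Sh85} showed that they cannot, but his argument uses the third dimension to let particles slip past one another. The two-dimensional evidence has pointed the other way: the exponential map is Fredholm~\cite{EMP, BMP}, and on the flat torus geodesics inherit the regularity of their endpoints~\cite{Heslin}. Drivas, Heslin, and Misio{\l}ek~\cite{DHM} call the question the \emph{strong hydrodynamical Hopf--Rinow problem}. They recently solved it near the identity on flat tori, and reduced the global problem on $\mathbb{T}^2$ to a condition on metric betweenness. To our knowledge no counterexample was known on any smooth compact surface, with or without boundary. We give one here.

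Let $M$ be a compact Riemannian surface diffeomorphic to a disc. The Euler equation for a velocity field $U$ tangent to $\partial M$ is
\begin{equation}\label{euler}
U_t+\nabla_UU=-\nabla P,\qquad \diver U=0.
\end{equation}
Its solutions are the geodesics of the $L^2$ metric on the group of area-preserving diffeomorphisms~\cite{Arnold}, and the usual setting for this geometry is the Sobolev group $\Diffmu^s(M)$ with $s>2$, as in Ebin--Marsden~\cite{EM}. We allow a larger class of paths. Call $\eta$ \emph{admissible} if it is the flow of a divergence-free field $W\in L^1([0,t_1];\mathrm{Lip}(M))$ tangent to $\partial M$. Its length is
$$\mathcal{L}(\eta)=\int_0^{t_1}\lVert W(t)\rVert_{L^2}\,dt,$$
and $\dist(\id,\xi)$ is the infimum of the lengths of admissible paths from $\id$ to $\xi$. Every piecewise $C^1$ path in $\Diffmu^s(M)$ starting at the identity is admissible.

\begin{theorem}\label{flattheorem}
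For every integer $k\ge2$ there are a compact simply connected domain $M\subset\mathbb{R}^2$ with real-analytic boundary and an area-preserving $C^k$ diffeomorphism $\xi$ of $M$ such that $\dist(\id,\xi)<\infty$, but
$$\mathcal{L}(\eta)>\dist(\id,\xi)$$
for every admissible path $\eta$ from $\id$ to $\xi$. The infimum is unchanged if we allow only concatenations of two flows of time-independent $C^k$ fields.
\end{theorem}

Taking $k\ge s+1$, we see that for every $s>2$ the strong Hopf--Rinow property fails in $\Diffmu^s(M)$ for some planar domain $M$. We can also say exactly what happens to minimizing sequences.

\begin{theorem}\label{limittheorem}
In Theorem \ref{flattheorem}, $\xi$ is the time-$\pi$ map of a continuous steady solution $U$ of \eqref{euler} which is real-analytic except at one interior fixed point, and $\dist(\id,\xi)=\pi\lVert U\rVert_{L^2}$. The velocities $W_j$ of any minimizing sequence, parametrized with constant speed on $[0,\pi]$, converge to $U$ in $L^2([0,\pi]\times M)$, and
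$$\int_0^\pi\lVert\curl W_j(t)\rVert_{L^2}\,dt\to\infty.$$
\end{theorem}

One might suspect that the finite smoothness of $\xi$ is to blame. If we allow some curvature, however, the endpoint can be a smooth rigid motion.

\begin{theorem}\label{isometrytheorem}
There are a smooth closed disc $M=-M\subset\mathbb{R}^2$ and a $C^\infty$ Riemannian metric on $M$ for which $\xi(\x)=-\x$ is an isometry, smoothly isotopic to the identity through area-preserving diffeomorphisms, but no admissible path from $\id$ to $\xi$ has length $\dist(\id,\xi)$. The infimum is unchanged if we allow only $C^\infty$ paths.
\end{theorem}

The mechanism has a parallel in the work of Preston and Sarria~\cite{PS} on axisymmetric blowup. They use reflection symmetry to produce a fixed point, and read the Lagrangian equation
\begin{equation}\label{jacobi}
\partial_t^2D\eta=-\nabla^2P\,D\eta
\end{equation}
at that point as a planar oscillator. Its radius solves the Ermakov--Pinney equation, and its winding ties the vorticity to conjugate points. To see what this says about our problem, consider the steady flows $U=(y/m,-mx)$ for $m>0$, all of which have pressure $\frac12(x^2+y^2)$. The stretching $\rho=\lvert D\eta\,e_1\rvert$ solves $\ddot\rho+\rho=m^2/\rho^3$, and at the first conjugate time we have $D\eta(\pi)=-I$ no matter how large the vorticity $-(m+1/m)$ is. So after exactly half a turn, the endpoint does not detect the vorticity. We construct a nonlinear flow in which the aspect ratio $m$ of the streamlines tends to zero at the fixed point.

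To prove that this flow minimizes, we compare actions one particle at a time, following Brenier~\cite{Brenier89}. His criterion would require $\nabla^2P\le I$, which we do not have. Instead we use a feature of two dimensions: adding a constant to the vorticity changes the index form along each trajectory (as used in \cite{Preston, PS}) without changing its integral over $M$. The nonlinear version of this fact is the invariance of the Calabi functional~\cite{Calabi}, which Eliashberg and Ratiu~\cite{ER} used to bound lengths from below.

The paper is arranged as follows. Section \ref{background} recalls two facts about area-preserving flows on a disc. In Section \ref{fixedpoint} we build the singular steady flow and show that its time-$\pi$ map is regular. Section \ref{criterion} contains the main estimate, along a single trajectory. In Section \ref{global} we integrate it to obtain Theorems \ref{flattheorem}--\ref{isometrytheorem}, and Section \ref{outlook} describes what remains open.

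\section{Background}\label{background}

Throughout, $M$ is a smooth closed disc in the plane of $\x=(x,y)$, with area form $dx\wedge dy$ and area $\lvert M\rvert$. The metric is Euclidean until the proof of Theorem \ref{isometrytheorem}. We write $\nabla^\perp H=(H_y,-H_x)$ and denote the flow of this field by $\phi^H_t$. For a path $\eta$ with velocity $W=(W^1,W^2)$, the \emph{action} and the \emph{Calabi functional} are
$$\A(\eta)=\frac12\int\!\!\int_M\lvert W\rvert^2\,d\x\,dt,\qquad \C(\eta)=\int\!\!\int_M y\,W^1\,d\x\,dt.$$
The second is additive under concatenation and does not depend on the parametrization. Any admissible path can be parametrized with constant speed on $[0,\pi]$, and then $\A=\mathcal{L}^2/2\pi$.

The following two facts are classical, and we include the short proofs.

\begin{lemma}\label{halfturn}
Suppose $H(-\x)=H(\x)$, the level sets of $H$ in $M\setminus\{0\}$ are regular simple closed curves around the origin, and each encloses area $2\pi H$. Then $\phi^H_\pi=-\id$.
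\end{lemma}

\begin{proof}
By the coarea formula, the period of an orbit is the derivative of the enclosed area with respect to $H$, which is $2\pi$. The map $-\id$ commutes with the flow and preserves each orbit, so it acts there as a shift in time. It has order two, so the shift is $\pi$.
\end{proof}

\begin{proposition}\label{calabi}
If two admissible paths have the same endpoint, their Calabi functionals differ by an integer multiple of $\frac12\lvert M\rvert^2$.
\end{proposition}

\begin{proof}
It suffices to consider a loop $\eta$. Write $W=\nabla^\perp H$ with $H=0$ on $\partial M$. For the closed trajectory $X=(x,y)$ starting at $\x$, put $\Sigma(\x)=\int\big(y\dot x-H(t,X)\big)\,dt$. If $X_0$ starts at $\x_0$, an integration by parts shows that $\Sigma(\x)-\Sigma(\x_0)$ equals
$$\int (y-y_0)(\dot x-\dot x_0)-\big[H(t,X)-H(t,X_0)-\nabla H(t,X_0)\cdot(X-X_0)\big]\,dt.$$
This is $O(\lvert\x-\x_0\rvert^2)$ by Gronwall's inequality, so $\Sigma$ is constant. On the boundary $\Sigma=\oint y\,dx\in\lvert M\rvert\mathbb{Z}$. Finally $\int_MyH_y=-\int_MH$ gives $\int_M\Sigma=2\,\C(\eta)$.
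\end{proof}

\section{A singular fixed point}\label{fixedpoint}

We look for a stream function with $\Delta\psi=\frac12\psi^{-1/2}$ which vanishes only at the origin. The singularity disappears if we use the horizontal velocity $u=\psi_y$ as a coordinate in place of $y$. This is the classical partial Legendre transform, and the same coordinate is standard for hydrostatic flows. Write $\alpha=(x,u)$. We seek the height $Y$, the vertical velocity $V$, and the Bernoulli function $E$ as functions of $\alpha$ solving
\begin{equation}\label{system}
Y_u=2EQ,\qquad V_u=Y_x,\qquad E_u=uQ,\qquad\text{where}\quad Q=\frac{1+Y_x^2}{1+2EV_x},
\end{equation}
with data
\begin{equation}\label{data}
Y(x,0)=0,\qquad V(x,0)=-2e(x)e'(x),\qquad E(x,0)=e(x).
\end{equation}

\begin{proposition}\label{CK}
Let $e(x)=\frac12x^2+O(x^6)$ be an even polynomial. Then \eqref{system}--\eqref{data} has a unique analytic solution near $\alpha=0$, and there is an analytic function $S$ with
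\begin{equation}\label{legendre}
S_u=Y,\qquad S_x=V,\qquad uY-S=E^2.
\end{equation}
The functions $E$ and $S$ are even in each variable, and
\begin{equation}\label{expansions}
\begin{gathered}
Q=1+O(\lvert\alpha\rvert^4),\qquad E=\tfrac12\lvert\alpha\rvert^2+O(\lvert\alpha\rvert^6),\\
S=\tfrac12x^2u^2+\tfrac1{12}u^4-\tfrac14x^4+O(\lvert\alpha\rvert^8).
\end{gathered}
\end{equation}
Adding $\gamma x^{2j}$ to $e$, with $j\ge3$, changes $E$ by $\gamma x^{2j}+O(\lvert\alpha\rvert^{2j+2})$, changes $Q$ by $O(\lvert\alpha\rvert^{2j+2})$, and changes $Y$ and $V$ by $O(\lvert\alpha\rvert^{2j+1})$.
\end{proposition}

\begin{proof}
The Cauchy--Kovalevskaya theorem gives existence and uniqueness, and uniqueness gives the symmetries. Since $V_u=Y_x$, we may define $S$ by $dS=V\,dx+Y\,du$ and $S(0)=0$. Then $uY-S=E^2$ holds at $u=0$, and both sides have $u$-derivative $2uEQ$. Integrating \eqref{system} in $u$ gives first $E=O(\lvert\alpha\rvert^2)$ and then $Y,V=O(\lvert\alpha\rvert^3)$. This yields the estimate for $Q$, and integrating again gives the rest of \eqref{expansions}.

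For the last claim, suppose the change in $Q$ vanishes to order $n$, and let $n'=\min(2j,n+2)$. Then $E$ changes by $\gamma x^{2j}+O(\lvert\alpha\rvert^{n+2})$, so $Y$ and $V$ change by $O(\lvert\alpha\rvert^{n'+1})$, and so $Q$ changes by $O(\lvert\alpha\rvert^{n'+2})$. Starting from $n=0$ and iterating, we reach $n=2j+2$.
\end{proof}

By \eqref{expansions}, near the origin we have
\begin{equation}\label{Ybounds}
\tfrac12\lvert\alpha\rvert^2\le Y_u\le2\lvert\alpha\rvert^2,\qquad \lvert Y_x\rvert\le2Y_u.
\end{equation}
Hence $Z(x,u)=\big(x,Y(x,u)\big)$ is a homeomorphism between neighborhoods of the origin, and an analytic diffeomorphism away from the origin. Define
$$\psi=E^2\circ Z^{-1},\qquad U=\nabla^\perp\psi,\qquad r=\sqrt{2E}\circ Z^{-1}.$$
Note that $r\circ Z=\lvert\alpha\rvert+O(\lvert\alpha\rvert^5)$.

\begin{proposition}\label{steady}
The field $U$ is a continuous steady solution of \eqref{euler}, with $U\circ Z=(u,V)$ and $\curl U=-r^{-2}$. Its trajectories are the images under $Z$ of the solutions of $\dot x=u$, $\dot u=a(x,u)$, where $a$ is smooth and
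\begin{equation}\label{acceleration}
a=-x+O(\lvert\alpha\rvert^5),\qquad V=uY_x+aY_u.
\end{equation}
The pressure $P$ is $C^1$, and $\nabla P\circ Z$ is smooth with
\begin{equation}\label{pressure}
\nabla P\circ Z=\big(x+O(\lvert\alpha\rvert^5),\,O(\lvert\alpha\rvert^3)\big).
\end{equation}
Near the origin $\lvert U\rvert/r^3$ is bounded below, and $\curl U$ is not square integrable.
\end{proposition}

\begin{proof}
By \eqref{legendre} we have $d(E^2)=u\,dY-V\,dx$, so $\psi_y=u$ and $\psi_x=-V$. In the variables $\alpha$, the derivatives with respect to $x$ and $y$ become
\begin{equation}\label{derivatives}
\partial_x-\frac{Y_x}{Y_u}\,\partial_u\qquad\text{and}\qquad\frac1{Y_u}\,\partial_u.
\end{equation}
Hence away from the origin
$$\Delta\psi=\frac{1+Y_x^2}{Y_u}-V_x=\frac1{2E}=\frac1{2\sqrt\psi}.$$
Since $\nabla_UU=\frac12\nabla\lvert U\rvert^2-\Delta\psi\,\nabla\psi$, equation \eqref{euler} holds there with $P=\sqrt\psi-\frac12\lvert U\rvert^2$. It holds weakly across the origin because $U$ and $P$ are continuous.

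Put $a=-E_x/Q$. Differentiating $uY-S=E^2$ in $x$ gives $V=uY_x+aY_u$, which says that $Z$ carries the field $(u,a)$ to $U$. Computing the acceleration of a trajectory, we get $-\nabla P\circ Z=(a,\,uV_x+aV_u)$, which gives \eqref{pressure}. The lower bound on $\lvert U\rvert$ follows from $V=xu^2-x^3+O(\lvert\alpha\rvert^7)$. Finally $\int r^{-4}\,d\x=\int Q\,d\alpha/(2E)=\infty$.
\end{proof}

We write $\phi_t$ for the resulting flow, which consists of area-preserving homeomorphisms fixing the origin. Let $T(h)$ be the period of the orbit $E=h$.

\begin{lemma}\label{period}
For every $N\ge2$ we can choose $e$ so that $T(h)=2\pi+h^N+O(h^{N+1})$.
\end{lemma}

\begin{proof}
Since $(u,a)=(E_u,-E_x)/Q$, we have $T(h)=\frac{d}{dh}\int_{E<h}Q\,d\alpha$. The integral of any smooth function over $\{E<h\}$ is a smooth function of $h\ge0$, since by the Morse lemma it extends to a smooth even function of $\sqrt h$. By \eqref{expansions}, $T=2\pi+O(h^2)$. Using polar coordinates and Proposition \ref{CK}, we see that adding $\gamma x^{2j}$ to $e$ changes $\int_{E<h}Q\,d\alpha$ by
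$$-\gamma(2h)^j\int_0^{2\pi}\cos^{2j}\theta\,d\theta+O(h^{j+1}).$$
So for $j=3,\dots,N+1$ in turn, we can prescribe the coefficient of $h^{j-1}$ in $T$ without disturbing the earlier ones.
\end{proof}

Given $k$, fix such a polynomial $e$ with $N\ge\max(6,2k+1)$. For small $\eps>0$ we define
$$M=\{r\le\eps\},\qquad \xi=\phi_\pi.$$
The domain $M$ is bounded by an analytic streamline and is symmetric in both axes. It is shaped like a peanut, with length of order $\eps$ and width of order $\eps^3$. From now on, constants denoted by $C$ or implied by $\lesssim$ and $O(\cdot)$ are independent of $\eps$.

\begin{proposition}\label{approximation}
The map $\xi$ is a $C^k$ diffeomorphism of $M$. For small $\delta>0$ it can be written as $\phi^{H_2}_\pi\circ\phi^{H_1}_\pi$, where $H_1\in C^\infty$ and $H_2\in C^{k+1}$ are constant on $\partial M$ and
$$\lvert\nabla H_1-\nabla\psi\rvert+\lvert\nabla H_2\rvert\lesssim\delta.$$
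\end{proposition}

\begin{proof}
Let $2\pi\bar\psi(\x)$ be the area enclosed by the streamline through $\x$, so that $d\bar\psi=(T/2\pi)\,d\psi$, and let $K=\psi-\bar\psi$. By Lemma \ref{period}, $K\circ Z$ is $E^{N+2}$ times a smooth function. Since $Y_u=2EQ$, each of the derivatives \eqref{derivatives} lowers the power of $E$ by at most two. Thus $K\in C^{k+1}(M)$. Flows generated by functions of $r$ commute, so Lemma \ref{halfturn} gives $\xi=-\phi^K_\pi$, which is a $C^k$ diffeomorphism.

Now we thicken the innermost streamlines. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
$$Y^\delta=Y+\kappa\delta^2u\,\chi(\lvert\alpha\rvert/\delta),\qquad Z_\delta=(x,Y^\delta).$$
If the constant $\kappa>0$ is small, then \eqref{Ybounds} shows that on $\{\lvert\alpha\rvert\le4\delta\}$ the derivative $Y^\delta_u$ is comparable to $\delta^2$, and $\lvert Y^\delta_x\rvert\lesssim\delta^2$. So $Z_\delta$ is an odd smooth diffeomorphism of $Z^{-1}(M)$ onto $M$, equal to $Z$ for $\lvert\alpha\rvert\ge2\delta$. Define
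$$A_\delta(h)=\int_{E<h}Y^\delta_u\,d\alpha,\qquad \psi_\delta=\frac1{2\pi}A_\delta(E)\circ Z_\delta^{-1}.$$
Then $\psi_\delta$ is smooth, satisfies the hypotheses of Lemma \ref{halfturn}, and equals $\bar\psi$ for $r\ge3\delta$. For $r\le3\delta$ we have $A_\delta'\lesssim\delta^2$, $\lvert\nabla E\rvert\lesssim\delta$, and $\lvert DZ_\delta^{-1}\rvert\lesssim\delta^{-2}$, so $\lvert\nabla\psi_\delta\rvert\lesssim\delta$ there.

Set $H_2=\chi(r/3\delta)K$ and $H_1=\psi_\delta+K-H_2$. These have the stated regularity. They satisfy the stated bounds because $H_1=\psi$ and $H_2=0$ for $r\ge6\delta$, while all the gradients are $O(\delta)$ for $r\le6\delta$. For $r\ge3\delta$ we have $H_1=\psi-H_2$. For $r\le3\delta$ we have $H_1=\psi_\delta$ and $\psi-H_2=\bar\psi$, and both have time-$\pi$ map $-\id$. Hence $\phi_\pi^{H_1}=\phi_\pi^{\psi-H_2}$ on all of $M$, and the factorization follows.
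\end{proof}

\section{A minimality criterion}\label{criterion}

The trajectories of $U$ are critical for the mechanical action, by \eqref{euler}, and also for the Hamiltonian action of $\psi$. We show that they minimize a combination of the two. For a curve $X=(x,y)$ put
$$L(X)=\big(\tfrac12\lvert\dot X\rvert^2-P(X)\big)+\big(\psi(X)-y\dot x\big).$$

\begin{proposition}\label{trajectory}
Let $\eps$ be sufficiently small. Let $X_0$ be a trajectory of $U$ in $M$ on which $r>0$, and let $\pi\le\tau\le\pi+r^4$. Then every $X\in H^1([0,\tau];M)$ which agrees with $X_0$ at $t=0$ and $t=\tau$ satisfies
$$\int_0^\tau L(X)-L(X_0)\,dt\ge r^4\int_0^\tau\lvert\dot X-\dot X_0\rvert^2\,dt.$$
\end{proposition}

The dangerous variation is the horizontal field $\sin t$, which to leading order solves the Jacobi equation \eqref{jacobi}. It changes the initial horizontal velocity. The second part of $L$ forces the height of a particle to follow its horizontal velocity, while the initial height is fixed. So this variation requires a rapid vertical motion, whose cost will dominate all the errors.

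\begin{proof}
Let $\nu=\pi/\tau$, so that $0\le1-\nu^2\lesssim r^4$. Write
$$X-X_0=(c\sin\nu t+w,\;z),\qquad \int_0^\tau w\sin\nu t\,dt=0.$$
Both $w$ and $z$ vanish at the endpoints, and $\lvert c\rvert+\lvert w\rvert+\lvert z\rvert\lesssim\eps$. Let $\alpha=(x,u)=Z^{-1}(X)$ and $\alpha_0=(x_0,\dot x_0)=Z^{-1}(X_0)$. For $s$ between $0$ and $c$ put
$$\beta_s=\alpha_0+s(\sin\nu t,\,\nu\cos\nu t).$$
Write $\beta=\beta_c=(x-w,\,v)$, so that $v=\dot x-\dot w$. With $R=r+\lvert c\rvert$ we have $\lvert\beta_s\rvert\lesssim R\lesssim\eps$. Thus all the points used below lie in the neighborhood where the functions of Section \ref{fixedpoint} are defined.

We measure separation by $d(\alpha,\beta)=(\lvert\alpha\rvert+\lvert\beta\rvert)^2\lvert\alpha-\beta\rvert$. This is comparable to $\big\lvert\lvert\alpha\rvert^2\alpha-\lvert\beta\rvert^2\beta\big\rvert$, so it obeys the triangle inequality up to a constant. With $\lVert\cdot\rVert$ the norm of $L^2(0,\tau)$, the positive terms will be
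$$B=S(x,v)-S(x,u)-Y(x,u)(v-u),\qquad \G=\int_0^\tau B\,dt+\lVert\dot w\rVert^2+\lVert\dot z\rVert^2.$$

\emph{Step 1: the height follows the velocity.} Since $S_{uu}\ge\frac12\lvert\alpha\rvert^2$, Taylor's formula gives $B\gtrsim(x^2+u^2+v^2)(u-v)^2$. Also $\alpha-\beta=(w,u-v)$ and $(\lvert\alpha\rvert+\lvert\beta\rvert)^2\lesssim x^2+u^2+v^2+w^2\lesssim\eps^2$. Hence $d(\alpha,\beta)^2\lesssim\eps^2B+\eps^4w^2$, and
\begin{equation}\label{step1}
\lVert d(\alpha,\beta)\rVert^2\lesssim\eps^2\G.
\end{equation}

\emph{Step 2: the Jacobi direction.} For $0\le t\le\eps$, the bounds \eqref{Ybounds} give
$$\partial_sY(\beta_s)=Y_x\sin\nu t+\nu Y_u\cos\nu t\gtrsim\lvert\beta_s\rvert^2.$$
Since $\beta_s$ is affine in $s$, the average of $\lvert\beta_s\rvert^2$ between $0$ and $c$ is comparable to $R^2$. Therefore
$$R^2\lvert c\rvert\lesssim\lvert Y(\beta)-Y(\alpha_0)\rvert\le\lvert z\rvert+\lvert Y(\alpha)-Y(\beta)\rvert\lesssim\sqrt\eps\,\lVert\dot z\rVert+d(\alpha,\beta).$$
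Squaring, averaging over $[0,\eps]$, and using \eqref{step1}, we get
\begin{equation}\label{step2}
R^4c^2\lesssim\eps\G.
\end{equation}

\emph{Step 3: the mechanical action.} Let $q=P-\frac12x^2$ and $f=x-x_0$. Since $\ddot X_0=-\nabla P(X_0)$, the first part of $L$ contributes
\begin{equation}\label{mechanical}
\tfrac12\big(\lVert\dot f\rVert^2-\lVert f\rVert^2\big)+\tfrac12\lVert\dot z\rVert^2-\int_0^\tau\big[q(X)-q(X_0)-\nabla q(X_0)\cdot(X-X_0)\big]\,dt.
\end{equation}
By orthogonality $\lVert\dot w\rVert^2\ge4\nu^2\lVert w\rVert^2\ge3\lVert w\rVert^2$, so the first term is at least $\frac13\lVert\dot w\rVert^2-Cr^4c^2$.

The square bracket is the integral of $\big(\nabla q\circ Z-\nabla q(X_0)\big)\cdot dZ$ along the segment from $\alpha_0$ to $\alpha$. By \eqref{pressure}, the components of $\nabla q\circ Z$ are smooth and vanish to orders $5$ and $3$. The components of $dZ$ vanish to orders $0$ and $2$. So the bracket is bounded in absolute value by
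$$C(\lvert\alpha\rvert+\lvert\alpha_0\rvert)^4\lvert\alpha-\alpha_0\rvert^2=Cd(\alpha,\alpha_0)^2\lesssim d(\alpha,\beta)^2+R^4c^2.$$
By \eqref{step1} and \eqref{step2}, the quantity \eqref{mechanical} is at least $\frac13\lVert\dot w\rVert^2+\frac12\lVert\dot z\rVert^2-C\eps\G$.

\emph{Step 4: the Hamiltonian action.} By \eqref{legendre},
$$\psi(X)-y\dot x=B-S(x,v)-Y(\alpha)\dot w,\qquad \psi(X_0)-y_0\dot x_0=-S(\alpha_0).$$
Now $S(x,v)=S(\beta)+V(\beta)w+O(\eps^2w^2)$ and $Y(\alpha)=Y(\beta)+O(d(\alpha,\beta))$. Using \eqref{step1}, we see that the second part of $L$ contributes
\begin{equation}\label{hamiltonian}
\int_0^\tau B\,dt-\int_0^\tau\big[S(\beta)-S(\alpha_0)\big]\,dt-\int_0^\tau\big[V(\beta)w+Y(\beta)\dot w\big]\,dt+O(\eps\G).
\end{equation}
Put $\Lambda_s=V(\beta_s)-\frac{d}{dt}Y(\beta_s)$. After integrating by parts, the second and third integrals become
$$\int_0^c\!\!\int_0^\tau\Lambda_s\sin\nu t\,dt\,ds\qquad\text{and}\qquad\int_0^\tau\Lambda_c\,w\,dt.$$
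Since $\ddot x_0=a(\alpha_0)$, formula \eqref{acceleration} gives
$$\Lambda_s=Y_u(\beta_s)\big(a(\beta_s)-a(\alpha_0)+s\nu^2\sin\nu t\big)=O(R^6\lvert c\rvert).$$
So both integrals are $O(\eps\G)$ by \eqref{step2}, and \eqref{hamiltonian} is at least $\int_0^\tau B\,dt-C\eps\G$.

Adding the two contributions gives at least $(\frac13-C\eps)\G$. On the other hand, \eqref{step2} gives $r^4\lVert\dot X-\dot X_0\rVert^2\lesssim\eps\G$. The proposition follows for small $\eps$.
\end{proof}

\section{Global geometry of the shortest path problem}\label{global}

When we integrate Proposition \ref{trajectory} over all particles, the terms $P$ and $\psi$ cancel by incompressibility, and $y\dot x$ becomes the Calabi functional. Some care is needed because a competitor might reach $\xi$ by turning the other way. Put
$$\A_*=\frac\pi2\int_M\lvert U\rvert^2\,d\x,\qquad \C_*=\pi\int_My\,\psi_y\,d\x.$$

\noindent
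\textbf{Proof of Theorem \ref{flattheorem}.}
The paths given by Proposition \ref{approximation} have the required form. As $\delta\to0$, their lengths tend to $\pi\lVert U\rVert_{L^2}$ and their Calabi functionals tend to $\C_*$. It remains to show that $\A(\eta)>\A_*$ for every admissible path $\eta$ from $\id$ to $\xi$ with constant speed on $[0,\pi]$. By Proposition \ref{calabi},
$$\C(\eta)=\C_*+\tfrac n2\lvert M\rvert^2\qquad\text{for some }n\in\mathbb{Z}.$$

If $n\ge0$, put $\tilde\eta=\eta$ and $\lambda\equiv1$. If $n<0$, let $\tilde\eta$ be the conjugate of $\eta$ by the reflection $y\mapsto-y$, and put $\lambda=T/\pi-1$, regarded as a function on $M$ which is constant on streamlines. In both cases $\A(\tilde\eta)=\A(\eta)$, and Lemma \ref{period} gives $0\le\lambda-1\lesssim r^{12}$. Let
$$\zeta(t,\x)=\phi_{\lambda(\x)t}(\x),$$
which is the area-preserving flow of $\lambda U$. We claim that
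\begin{equation}\label{comparison}
\tilde\eta(\pi)=\zeta(\pi)\qquad\text{and}\qquad\C(\tilde\eta)\ge\C(\zeta).
\end{equation}
This is clear if $n\ge0$. If $n<0$, then since the reflection reverses $U$, we have $\tilde\eta(\pi)=\phi_{-\pi}=\zeta(\pi)$. Also $\C(\tilde\eta)=-\C(\eta)\ge\frac12\lvert M\rvert^2-\C_*$. The stream function of $\lambda U$ is $2\bar\psi-\psi$, so
$$\C(\zeta)=\int_M\big(\lvert M\rvert-2\pi\bar\psi\big)\,d\x-\C_*=\tfrac12\lvert M\rvert^2-\C_*,$$
which proves \eqref{comparison}.

For almost every $\x$, the curves $X=\tilde\eta(\cdot,\x)$ and $X_0=\zeta(\cdot,\x)$ are in $H^1$ and have the same endpoints. Slow both down by the factor $\lambda$ and apply Proposition \ref{trajectory} with $\tau=\lambda\pi$. Returning to $[0,\pi]$, we get
$$\int_0^\pi L_\lambda(X)-L_\lambda(X_0)\,dt\ge r^4\lVert\dot X-\dot X_0\rVert^2,\qquad L_\lambda=\tfrac12\lvert\dot X\rvert^2+\lambda^2(\psi-P)-\lambda y\dot x.$$
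Since $\psi$ and $P$ are Lipschitz, replacing $L_\lambda$ by $L$ changes the left side by at most $C(\lambda-1)\lVert\dot X-\dot X_0\rVert$. Hence
$$\int_0^\pi L(X)-L(X_0)\,dt\ge\tfrac12r^4\lVert\dot X-\dot X_0\rVert^2-C(\lambda-1)^2r^{-4}.$$

Now integrate over $\x\in M$. The left side becomes $\A(\eta)-\A(\zeta)-\C(\tilde\eta)+\C(\zeta)$, which by \eqref{comparison} is at most $\A(\eta)-\A(\zeta)$. Moreover
$$\A(\zeta)=\frac\pi2\int_M\lambda^2\lvert U\rvert^2\,d\x\ge\A_*+\pi\int_M(\lambda-1)\lvert U\rvert^2\,d\x.$$
Since $(\lambda-1)r^{-4}\lesssim r^8\lesssim\eps^2\lvert U\rvert^2$, we conclude for small $\eps$ that
\begin{equation}\label{main}
\A(\eta)\ge\A_*+\int_M(\lambda-1)\lvert U\rvert^2\,d\x+\frac12\int_0^\pi\!\!\int_Mr^4\lvert\partial_t\tilde\eta-\partial_t\zeta\rvert^2\,d\x\,dt.
\end{equation}
Thus $\A(\eta)\ge\A_*$. Equality would force $\lambda\equiv1$ and $\tilde\eta=\phi$, so that the velocity of $\tilde\eta$ would be $U$. But $U$ is not Lipschitz.\hfill$\square$

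\medskip
\noindent
\textbf{Proof of Theorem \ref{limittheorem}.}
Only the statements about a minimizing sequence $\eta_j$ remain. Since $T>2\pi$ on $M\setminus\{0\}$, the middle term of \eqref{main} is a fixed positive number when $n<0$. So $n\ge0$ for large $j$, and \eqref{main} shows that $\partial_t\eta_j\to\partial_t\phi$ in measure. The $L^2$ norms converge because $\A(\eta_j)\to\A_*$. Hence $\partial_t\eta_j\to\partial_t\phi$ and $\eta_j\to\phi$ in $L^2([0,\pi]\times M)$. Since $U$ is continuous, the norm
$$\lVert W_j-U\rVert_{L^2([0,\pi]\times M)}=\lVert\partial_t\eta_j-U\circ\eta_j\rVert_{L^2([0,\pi]\times M)}$$
tends to zero.

Every subsequence therefore has a further subsequence along which $W_j(t)\to U$ in $L^2(M)$ for almost every $t$. For such $t$ we have $\lVert\curl W_j(t)\rVert_{L^2}\to\infty$, because $\curl U\notin L^2$. Fatou's lemma finishes the proof.\hfill$\square$

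\medskip
To make the period exactly $2\pi$ we would need infinitely many steps in Lemma \ref{period}, and we do not know that the resulting series converges. We get around this by absorbing the error into the metric.

\medskip
\noindent
\textbf{Proof of Theorem \ref{isometrytheorem}.}
Call a smooth function \emph{negligible} if it vanishes to infinite order at the origin. Let $N\to\infty$ in Lemma \ref{period}. By Proposition \ref{CK}, each Taylor coefficient of $E$, $Y$, and $V$ is eventually constant. By Borel's lemma we may choose smooth functions with the limiting Taylor series and the same symmetries. They satisfy \eqref{system} and $d(E^2)=u\,dY-V\,dx$ up to negligible errors.

The bounds \eqref{Ybounds} still hold, so $Z=(x,Y)$ is again a local homeomorphism, and $\lvert\alpha\rvert^3\lesssim\lvert Z(\alpha)\rvert\lesssim\lvert\alpha\rvert$. By \eqref{derivatives}, each derivative of $Z^{-1}$ grows at most like a power of $1/\lvert\alpha\rvert$. Hence a function is negligible in $\alpha$ if and only if it is negligible in $\x$. It remains so after division by $E$ or $Y_u$.

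Define $2\pi\psi$ to be the area enclosed by the level curves of $E\circ Z^{-1}$, and let $U=\nabla^\perp\psi$. The period is now exactly $2\pi$, and $\phi_\pi=-\id$ by Lemma \ref{halfturn}. By our choice of Taylor series, $\psi\circ Z-E^2$ is negligible, and hence so is $\psi_y\circ Z-u$. We now use $\psi_y$ as the coordinate $u$, and redefine $E=\sqrt\psi$, $V=-\psi_x$, and $S=uY-E^2$. These are negligible changes, and after them \eqref{legendre} holds exactly. So does \eqref{acceleration}, with $a=(V-uY_x)/Y_u$, which differs negligibly from $-E_x/Q$. The expansions \eqref{expansions} are unchanged, and
$$F=\Delta\psi-\tfrac12\psi^{-1/2}$$
is negligible.

Away from the origin, define a one-form and a metric by
$$\vartheta=\psi_y\,dx-\psi_x\,dy+\Big(\int_0^1sF(s\x)\,ds\Big)(x\,dy-y\,dx),\qquad g=\frac{\vartheta\otimes\vartheta+d\psi\otimes d\psi}{\vartheta(U)}.$$
If $F$ were zero, $g$ would be Euclidean. Since $\lvert U\rvert\gtrsim r^3$ and each derivative of $U$ grows at most like a power of $1/r$, the tensor $g-I$ is negligible. So $g$ extends to a smooth metric near the origin. Both reflections change $\vartheta$ to $-\vartheta$, so they and $-\id$ are isometries.

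We have $g(U,\cdot)=\vartheta$ and $\vartheta\wedge d\psi=\vartheta(U)\,dx\wedge dy$, so the area form of $g$ is $dx\wedge dy$. Also $d\vartheta=-\frac12\psi^{-1/2}\,dx\wedge dy$, and therefore
$$g(\nabla_UU,\cdot)=\iota_Ud\vartheta+\tfrac12d\big(\vartheta(U)\big)=-dP,\qquad P=\sqrt\psi-\tfrac12\vartheta(U).$$
Thus $U$ is a steady solution of \eqref{euler} for $g$. The components of $dP$ differ negligibly from those of $-U\cdot\nabla U$, so they satisfy \eqref{pressure}.

Take $M=\{r\le\eps\}$ as before, and use $g$ in the kinetic term of $L$. The only change in the proof of Proposition \ref{trajectory} is in Step 3. The linear terms still cancel, but \eqref{mechanical} acquires the second-order Taylor remainder of $\frac12(g(X)-I)(\dot X,\dot X)$ at $(X_0,\dot X_0)$. This is at most
$$C(\lvert X\rvert+\lvert X_0\rvert)^4\big(\lvert X-X_0\rvert^2+\lvert\dot X-\dot X_0\rvert^2\big)$$
in absolute value. Since $\lvert X\rvert+\lvert X_0\rvert\lesssim R+\lvert w\rvert+\lvert z\rvert\lesssim\eps$, its integral is $O(R^4c^2+\eps^4\G)=O(\eps\G)$. So Proposition \ref{trajectory} still holds.

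Propositions \ref{calabi} and \ref{approximation} do not involve the metric. In the latter we now have $K=H_2=0$, so the approximating paths are flows of $C^\infty$ fields. The proof of Theorem \ref{flattheorem} therefore applies, with $\lambda\equiv1$ in both cases.\hfill$\square$

\section{Outlook}\label{outlook}

Our results show that there is no general strong Hopf--Rinow theorem for two-dimensional fluids. They do not decide the question on a surface given in advance, such as the round disc or the flat torus, since our boundary is a streamline of a local solution. In the Euclidean case the domain also depends on $k$, and we do not know whether one can take $k=\infty$. Finally, we have not excluded smooth geodesics from $\id$ to $\xi$ which fail to minimize, so the surjectivity of the exponential map remains open.

The problem has a magnetic counterpart. In the reduced model of a long line-tied flux tube~\cite{vB}, equilibria solve the two-dimensional Euler equation with the axial coordinate as time, the vorticity as current, and $\xi$ as the footpoint map. Parker~\cite{Parker} argued that smooth footpoint maps can force singular currents. For energy minimizers in this model, Theorem \ref{limittheorem} gives a $C^k$ footpoint map which forces a current that is infinite along one field line. We expect, but have not proved, that narrowing the waist of $M$ further would spread this line into a sheet.

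\end{document}
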